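\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{prop}{Proposition}[section]
\newtheorem{assump}[prop]{Assumptions}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{theo}[prop]{Theorem}
\newtheorem{coro}[prop]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\n}{\nabla}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\title{On blow up without vacuum for the Euler-Korteweg system driven by a smooth potential}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We consider the Euler-Korteweg system on the torus of dimension at least two, with any pressure law and any capillarity other than the quantum one. We prove that an arbitrarily small potential force, smooth in space and time, can drive the fluid from rest to a singularity in finite time. The velocity and the density gradient stay bounded and the density converges uniformly to a constant, while all the energy of the motion goes to infinite frequency.
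As a consequence, the quantum capillarity is the only one for which bounds on the density prevent the blow up of smoothly forced potential flows.
\end{abstract}

\section{Introduction}
On $\T^d=(\R/2\pi\Z)^d$, a capillary fluid in an external potential $V(t,x)$ obeys
\begin{equation}\label{EK}
\left\{
\begin{array}{l}
\partial_t\rho+\dv(\rho u)=0,\\
\partial_tu+u\cdot\n u+\n g(\rho)=\n\big(K(\rho)\Delta\rho+\frac12K'(\rho)|\n\rho|^2\big)-\n V.
\end{array}\right.
\end{equation}
Here $g$ and $K>0$ are smooth functions on $(0,\infty)$. The standard model of capillarity has $K$ constant, and $K=c/\rho$ describes quantum fluids. We only consider potential flows $u=\n\phi$.

For $V=0$, local well-posedness is due to Benzoni-Gavage, Danchin and Descombes \cite{BDD} on $\R^d$, and to Berti, Maspero and Murgante \cite{BMM} on $\T^d$. The continuation criterion of \cite{BDD} leaves two ways for a smooth solution to break down. Either the density leaves every compact subset of $(0,\infty)$, or
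\[
\int_0^T\|\Delta\rho\|_\infty+\|\n u\|_\infty\,dt=\infty .
\]
Audiard \cite{A} described blow up for this system as an open problem, and gave an example of the first kind for quantum fluids. For potential quantum flows nothing else can happen, even with a smooth force. We show that for every other capillarity, derivatives can blow up while the density is almost constant, already in dimension two.

\begin{theo}\label{main}
Let $d\geq2$, and let $\alpha>0$ satisfy $K(\alpha)+\alpha K'(\alpha)\neq0$. For all $\cE>0$, $\varepsilon>0$ and $p_0\in\N$, there exist $T<\infty$ and
\[
V\in C^\infty(\R\times\T^d;\R),\qquad \operatorname{supp}V\subset[0,T]\times\T^d,\qquad \|V\|_{C^{p_0}}\leq\varepsilon,
\]
such that \eqref{EK} has a smooth potential solution on $[0,T)$, with initial data $(\alpha,0)$, satisfying:
\begin{enumerate}
\item $\|\rho-\alpha\|_\infty\leq\varepsilon$ and $\|\n\rho\|_\infty+\|u\|_\infty\leq C(\alpha,K)\sqrt\cE$ on $[0,T)$.
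\item As $t\to T$, $\rho\to\alpha$ uniformly and $(\n\rho,u)\rightharpoonup0$ in $L^2$, but
\[
\frac1{(2\pi)^d}\int_{\T^d}\frac{\rho|u|^2+K(\rho)|\n\rho|^2}{2}\,dx\longrightarrow\cE.
\]
\item $\|(\n\rho,u)(t)\|_{H^s}\to\infty$ as $t\to T$, for every $s>0$.
\end{enumerate}
\end{theo}

No condition is imposed on the pressure, and for constant $K$ every $\alpha$ is allowed. The force and the periodicity are both used in the proof. We make no claim about $V=0$ or about $\R^d$.

\begin{coro}\label{dicho}
Let $d\geq2$. The following are equivalent.
\begin{enumerate}
\item $\rho K(\rho)$ is constant.
\item For every $V\in C^\infty(\R\times\T^d)$ and $T<\infty$, every smooth potential solution of \eqref{EK} on $[0,T)$ whose density stays in a compact subset of $(0,\infty)$ is bounded in all Sobolev spaces.
\end{enumerate}
\end{coro}

\begin{coro}\label{corNLS}
Let $h$ be smooth and real valued, with $(\rho h'(\rho)^2)'\neq0$ at $\rho=\alpha$, for example $h(\rho)=\rho$. There are real potentials $V\in C^\infty_c(\R\times\T^2)$, arbitrarily small in any given $C^p$, such that the defocusing equation
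\begin{equation}\label{QNLS}
i\partial_tU+\Delta U+h'(|U|^2)\Delta\big(h(|U|^2)\big)U=(|U|^2+V)U,\qquad U|_{t=0}=\sqrt\alpha,
\end{equation}
has a smooth solution which stays bounded in $W^{1,\infty}$ and blows up at a finite time in every $H^s$, $s>1$.
\end{coro}

We review the related literature before describing the proof.

\paragraph{Strong solutions} On $\R^d$ with $d\geq3$, small localized irrotational perturbations of a stable constant state are global (Audiard and Haspot \cite{AH}). With vorticity, the lifespan is at least of the order of the inverse of the solenoidal part of the data \cite{A}. See \cite{KTY} for recent lower bounds when $d\geq2$. These results use dispersive decay, which is absent on the torus.

\paragraph{Energy cascades} Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT} obtained arbitrarily large finite growth of Sobolev norms for the cubic Schr\"odinger equation on $\T^2$. For unbounded growth in infinite time, see \cite{Chen}. The use of a smooth potential to create growth goes back to Bourgain \cite{Bo}.

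Closest to our setting, Giuliani and Scandone \cite{GS} proved large finite growth for quantum fluids near a constant density. Cacchi\`o, Giuliani, Iandoli and Scandone \cite{CGIS} proved it for \eqref{QNLS} near $U=0$, when $V=0$ and $h$ vanishes to second order at the origin. Both papers raise the question of cascades for general Euler-Korteweg fluids. Their cascades need no force, and are driven by four-wave interactions. Ours uses three-wave interactions, whose rate increases with the frequency, and is completed in finite time.

\paragraph{Blow up} Besides the vacuum formation of \cite{A}, implosion is known for supercritical defocusing Schr\"odinger equations in high dimension \cite{MRRS} and for viscous Korteweg fluids in dimension three \cite{HG}. In those examples the density is unbounded.

Singularities under smooth forcing have recently been constructed for several incompressible models, following C\'ordoba and Mart\'inez-Zoroa \cite{CM}; see \cite{ABC,O}. We borrow from these works the principle of building the solution scale by scale and defining the force as a residual. Our singularity is of a different nature, since the energy remains spread over the whole torus. The idea of a finite circuit of modes reproducing itself at a smaller scale is that of Tao \cite{Tao}.

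\paragraph{A controlled three-wave cascade} At high frequency the dispersion relation is $\omega=|k|^2$, so $k_1$, $k_2$ and $k_1+k_2$ resonate when $k_1\perp k_2$. The interaction coefficient is proportional to $(\rho K)'$. Waves of frequency $\lambda$ and energy one interact in time $1/\lambda$, which is summable over dyadic scales.

We shift the wave vectors slightly, so as to destroy all resonances. A chosen triad $\tau$ can then be switched on by a tiny slow modulation of the density, of amplitude $\theta_\tau$, which supplies the missing momentum. This is the quasi-phase matching of nonlinear optics \cite{ABDP}. Heuristically, the three amplitudes satisfy
\begin{equation}\label{toy}
\frac i\lambda z_0'=\Omega_0z_0+\theta_\tau z_1z_2,\qquad
\frac i\lambda z_1'=\Omega_1z_1+\overline{\theta_\tau}z_0\overline{z_2},\qquad
\frac i\lambda z_2'=\Omega_2z_2+\overline{\theta_\tau}z_0\overline{z_1},
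\end{equation}
where the $\Omega_j$ are nonlinear frequency shifts.

There are two obstacles to the smoothness of $V$. First, $V$ must balance the slow stress of the triad, which is proportional to $z_1z_2\overline{z_0}$. We therefore store the energy in four \emph{strong} modes that have no three-wave interaction with each other, and pass it through twelve \emph{weak} modes. The weak modes act as catalysts: they are grown from negligible seeds at the start of each step, and removed at its end. Second, the frequencies $\lambda\Omega_j$ are too large for a smooth force to follow. We cancel them with a second family of modulations, which play the role of Moser's counterterms \cite{Mo}.

Each step converts a standing wave into a standing wave whose frequency is $\sqrt2$ times larger, and leaves behind an error smaller than any prescribed power of $1/\lambda$.

\paragraph{Organization of the article} Section \ref{secnot} contains the notations. Section \ref{secconf} describes the sixteen modes, whose non resonance properties are proved in appendix \ref{app}. In section \ref{secred} we reduce \eqref{EK} to equations on these modes. We solve them in section \ref{secstep}, and conclude in section \ref{secend}.

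\section{Notations and reformulation}\label{secnot}
\paragraph{Reformulation of the equations}
A solution on $\T^2$ is a solution on $\T^d$. After rescaling density, velocity and time, we may work under the following.
\begin{assump}
$d=2$, $\alpha=1$, $K(1)=1$, $g(1)=0$ and $\Gamma:=(1+K'(1))/4\neq0$.
\end{assump}
Set $r=\rho-1$ and $\psi=r+i\phi$. Up to a function of time in $V$, \eqref{EK} is
\begin{equation}\label{eqpsi}
i\partial_t\psi+\Delta\psi-\cN(\psi)=V,
\end{equation}
\[
\cN(\psi)=\tfrac12|\n\phi|^2+g(\rho)+(1-K(\rho))\Delta r-\tfrac12K'(\rho)|\n r|^2-i\dv(r\n\phi).
\]
The imaginary part of \eqref{eqpsi} is the conservation of mass. For the real $L^2$ scalar product, $\cN$ is the gradient of the translation invariant functional
\begin{equation}\label{ham}
\int\Big(\tfrac12r|\n\phi|^2+\tfrac12(K(\rho)-1)|\n r|^2+\int_1^\rho g\Big).
\end{equation}
Its quadratic part with two derivatives is
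\[
\cN_2(\psi)=\tfrac12|\n\phi|^2-K'(1)\big(r\Delta r+\tfrac12|\n r|^2\big)-i\dv(r\n\phi).
\]
\begin{lemma}\label{coef}
Let $k_0=k_1+k_2$ with $k_1\perp k_2$, and $\psi=\sum z_ne^{ik_n\cdot x}$. In $\cN_2(\psi)$, the terms $z_1z_2e^{ik_0\cdot x}$ and $z_0\overline{z_2}e^{ik_1\cdot x}$ both have coefficient $\Gamma|k_0|^2$. If $\psi=W+ze^{ik\cdot x}$ with $W$ a real constant, the term $Wze^{ik\cdot x}$ has coefficient $2\Gamma|k|^2$.
\end{lemma}
\begin{proof}
Insert $r=(\psi+\overline\psi)/2$ and $\phi=(\psi-\overline\psi)/2i$. The three terms of $\cN_2$ contribute $0$, $K'(1)|k_0|^2/4$, $|k_0|^2/4$ in the first case. They contribute $|k_2|^2/4$, $K'(1)|k_0|^2/4$, $|k_1|^2/4$ in the second, and $0$, $K'(1)|k|^2/2$, $|k|^2/2$ in the third.
\end{proof}

\paragraph{Constants and parameters}
Until section \ref{secend} we fix $\cE$, a large integer $N$, and $\delta\in(0,\delta_0)$. The integer $\lambda$ is large in terms of these, and
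\[
\lambda^\delta\leq M\leq\lambda^{\delta_0},\qquad \hbar=M/\lambda,\qquad A=\lambda^{-1/20}.
\]
The waves have frequency of order $\lambda$, the modulations have frequency of order $M^2$, and $s=Mt$ is the slow time. The weak modes have relative amplitude at most of order $A$.

Constants in $\lesssim$, $\sim$ and $O(\cdot)$ may depend on $K,g,\cE,N,\delta$, but not on $\lambda$ or $M$. We write $M^{C}$ for powers of $M$ with an absolute exponent. The absolute constant $\delta_0\leq1/100$ is so small that all of these are at most $\lambda^{1/100}$. Bounds on functions of $s$ are meant to hold also for any fixed number of derivatives.

\section{The resonant configuration}\label{secconf}
\paragraph{Modes and triads}
Let $S=\{\pm a,\pm b,\pm v_1,\dots,\pm v_6\}\subset\Z^2$, where
\begin{gather*}
a=(10,0),\quad b=(14,2),\quad v_1=(5,5),\quad v_2=(5,-5),\\
v_3=(0,10),\quad v_4=(10,10),\quad v_5=(2,-4),\quad v_6=(12,6).
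\end{gather*}
We call $\pm a,\pm b$ strong and the other modes weak. We use ten triads, namely the following orthogonal decompositions and their opposites:
\begin{gather*}
\tau_1:\ a=v_1+v_2,\qquad \tau_2:\ v_3=v_1+(-v_2),\qquad \tau_3:\ v_4=a+v_3,\\
\tau_4:\ v_4=v_6+(-v_5),\qquad \tau_5:\ b=v_5+v_6.
\end{gather*}
Let $(e_j)_{j\in S}$ be the canonical basis of $\Z^S$. To a triad $\tau:j_0=j_1+j_2$ we associate $\beta_\tau=e_{j_0}-e_{j_1}-e_{j_2}$. With $\tilde\beta_n=\beta_{\tau_n}+\beta_{-\tau_n}$, we have
\begin{equation}\label{net}
(e_b+e_{-b})-2(e_a+e_{-a})=-\tilde\beta_1+\tilde\beta_2+\tilde\beta_3-\tilde\beta_4+\tilde\beta_5.
\end{equation}
Thus the triads can convert $\pm a$ into $\pm b$ without consuming any weak mode.

Two distinct modes $i,j$ are \emph{neighbours} if $i\cdot j\in\{0,|i|^2,|j|^2\}$. Let $\cP$ be the set of pairs of neighbours. By inspection:
\begin{enumerate}
\item[(S1)] No two strong modes are neighbours.
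\item[(S2)] $v_5$ is a neighbour of both $a$ and $b$. The mode $v_6$ is not a neighbour of $\pm a$, and $v_1,\dots,v_4$ are not neighbours of $\pm b$.
\item[(S3)] Apart from opposite pairs, the only parallel modes are $\pm v_1$ and $\pm v_4=\pm2v_1$.
\end{enumerate}
Identify $\R^2$ with $\mathbb{C}$. The similarity $j\mapsto(7+i)\overline j/5$ maps $S$ to a set $S'\subset\Z^2$, and $(a,b)$ to $(b,2a)$. Everything below applies equally to $S'$. All these modes have length at most $20$.

\paragraph{Offsets}
The actual wave vector of the mode $j$ will be $\lambda j+c_j$, with $c_j\in\Z^2$. We set $n_j=j\cdot c_j$ and $\eta_\tau=\sum_j\beta_{\tau,j}c_j$. We also attach a vector $\eta_\gamma\in\Z^2$ to each $\gamma\in\cP$. For $m=(\ell,q)\in\Z^S\times\Z^\cP$, define
\begin{gather*}
k(m)=\sum\ell_jj,\qquad w(m)=\sum\ell_j|j|^2,\qquad n(m)=\sum\ell_jn_j,\\
c(m)=\sum\ell_jc_j+\sum q_\gamma\eta_\gamma,\qquad D(m)=2n(m)-2k(m)\cdot c(m).
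\end{gather*}
There are three classes of indices:
\begin{itemize}
\item \emph{far} indices, for which $w\neq|k|^2$;
\item \emph{wave} indices, for which $w=|k|^2>0$, and among which the $e_j$ are called \emph{principal};
\item \emph{null} indices, for which $k=0$ and $w=0$, and among which those with $n=0$ are called \emph{slow}.
\end{itemize}
For $\gamma=\{i,j\}\in\cP$, set $\ell_\gamma=e_i+e_j$ if $i\perp j$, and $\ell_\gamma=e_j-e_i$ if $i\cdot j=|i|^2$. This is a wave index. The basis of $\Z^\cP$ is denoted $(e_\gamma)$.

We say that $(c_a,c_{-a})$ is \emph{$M$-admissible} if
\begin{equation}\label{adm}
|c_{\pm a}|\leq M^2,\quad a\cdot c_a=a\cdot c_{-a},\quad |k\cdot(c_a+c_{-a})|\geq M\ \text{ for }k\in\Z^2,\ 0<|k|\leq20.
\end{equation}

\begin{prop}\label{offsets}
Fix $L$, let $M$ be large and let $(c_a,c_{-a})$ be $M$-admissible. One can choose the other $c_j$ and the $\eta_\gamma$, all $O(M^2)$, so that, with constants depending on $L$:
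\begin{enumerate}
\item Each $\beta_\tau$ is slow.
\item $|D(m)|\geq M$ for every non principal wave index with $|m|\leq L$.
\item $|k\cdot\eta_\tau|\sim|k\cdot\eta_\gamma|\sim M^2$ for $k\in\Z^2$, $0<|k|\leq20L$.
\item $|D(\ell_\gamma+q)|\sim M^2$ if $|q|\leq1$ and $q\neq e_\gamma$. On the other hand $|D(\ell_\gamma+e_\gamma)|\sim M$, and $D(\ell_\gamma+e_\gamma)D(\ell_\gamma)<0$.
\item $(c_b,c_{-b})$ satisfies \eqref{adm} with $(a,M)$ replaced by $(b,M')$, for every $M'\in[M,2M]$.
\end{enumerate}
\end{prop}
Here $|m|$ is the $\ell^1$ norm. The proof is elementary and is given in appendix \ref{app}.

\section{Reduction to sixteen modes}\label{secred}
\subsection{Preparation of the equations}
As in multiphase geometric optics \cite{JMR}, we look for $\psi=\lambda^{-1}\Psi(s,y)$, with $y\in\T^S\times\T^\cP$ evaluated at
\begin{equation}\label{phases}
y_j=(\lambda j+c_j)\cdot x-\int^t\big(\lambda^2|j|^2+2\lambda n_j+\lambda\sigma_j\big)\,dt,\qquad y_\gamma=\eta_\gamma\cdot x.
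\end{equation}
The constants of integration are arbitrary. The frequency corrections have the form $\sigma_j=\sigma'(s)|j|^2+\sigma''(s)\cdot j$, so that $\sigma\cdot\ell=0$ on null indices. In particular, for $m$ slow, $e^{im\cdot y}$ is independent of $t$ and has spatial frequency $c(m)$.

On profiles, $\n$ has symbol $i(\lambda k+c)$. The left hand side of \eqref{eqpsi} becomes $\mathcal R(\Psi)$, with Fourier coefficients
\begin{equation}\label{lift}
\mathcal R(\Psi)_m=\Big(i\hbar\partial_s+\lambda(w-|k|^2)+D+\sigma\cdot\ell-\frac{|c|^2}{\lambda}\Big)\Psi_m-\cN(\lambda^{-1}\Psi)_m.
\end{equation}
We prescribe the slow part of $\re\Psi$ to be
\[
W=2M^{3/2}\re\Big(\sum_\tau\theta_\tau(s)e^{i\beta_\tau\cdot y}+\sum_\gamma\vartheta_\gamma(s)e^{iy_\gamma}\Big),\qquad\theta_\tau\in\mathbb{C},\quad\vartheta_\gamma\in\R.
\]
The \emph{data} are $\theta$, $\vartheta$, $\sigma$ and the principal amplitudes $z_j(s)$, $j\in S$.

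\paragraph{Polynomials}
In this section a \emph{polynomial} is a linear combination of products of some $e^{im\cdot y}$ with a monomial in the data, their conjugates and their $s$-derivatives. Degrees, orders of derivatives and $|m|$ are bounded in terms of $N$ and $\delta$. A polynomial is $O(\epsilon)$ if all its coefficients are. An \emph{amplitude of $j$} means $z_j$, $\overline{z_j}$ or one of their derivatives.

We compute modulo $O(\lambda^{-5N})$. Since $M\geq\lambda^\delta$, this lets us replace $K$, $g$ and the exponentials below by Taylor polynomials, and stop every iteration after a bounded number of steps. Hence all indices satisfy $|m|\leq L$, for some $L(N,\delta)$ independent of the offsets. We apply proposition \ref{offsets} with this $L$.

Give $z_j$ the \emph{weight} $e_j$, $\theta_\tau$ the weight $\beta_\tau$, and $\vartheta,\sigma$ the weight $0$. Conjugation changes the sign of a weight, and differentiation preserves it. All our operations commute with translations in the $y_j$. Therefore the coefficient of $e^{i(\ell,q)\cdot y}$ always consists of monomials of weight $\ell$.

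\paragraph{The gauge}
For $k\neq0$ set
\[
G_k=e^{\chi_k},\qquad\chi_k=-\Gamma|k|^2\sum_m\frac{W_m}{k\cdot c(m)}e^{im\cdot y}.
\]
The function $\chi_k$ is purely imaginary, and it is $O(M^{-1/2})$ by proposition \ref{offsets}(3). If $f$ is supported on wave indices, let $f_k$ be its part with $k(m)=k$, and let $Gf=\sum_kG_kf_k$. For $m'$ slow we have $D(m+m')=D(m)-2k(m)\cdot c(m')$. Thus
\begin{equation}\label{gauge}
(D-2\Gamma|k|^2W)(G_kf_k)=G_kDf_k.
\end{equation}
After this conjugation, the resonant interactions of lemma \ref{coef} become
\[
Q(f)_k=\Gamma\sum_{\substack{\{k_1,k_2\}\\k_1+k_2=k}}|k|^2\,\overline{G_k}G_{k_1}G_{k_2}f_{k_1}f_{k_2}
+\Gamma\sum_{k_0-k_2=k}|k_0|^2\,\overline{G_k}G_{k_0}\overline{G_{k_2}}f_{k_0}\overline{f_{k_2}},
\]
where $k_1\perp k_2$ in the first sum and $k\perp k_2$ in the second. Let $f^0$ be the polynomial supported on wave indices such that
\begin{equation}\label{model}
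f^0_{e_j}=z_j,\qquad (D+\sigma\cdot\ell)f^0_m=Q(f^0)_m\quad\text{for $m$ non principal}.
\end{equation}
It is obtained by iteration, each division by $D$ gaining a factor $1/M$. Its non principal part is $O(1/M)$.

Every term of $Q(f^0)$ comes from a binary tree of products, whose innermost product pairs two neighbours. By (S1),
\begin{equation}\label{weak}
\text{every monomial of $Q(f^0)$ and of $f^0-\textstyle\sum z_je^{iy_j}$ contains a weak amplitude.}
\end{equation}

\subsection{Elimination of the non principal modes}
\begin{prop}\label{reduction}
There are polynomials $\Psi$, $V$ and $E_j$ ($j\in S$), with $V$ real and supported on slow indices, and $E_j$ independent of $y$ and of weight $e_j$, such that
\begin{equation}\label{red}
\mathcal R(\Psi)=V+\sum_{j\in S}E_jG_je^{iy_j}+O(\lambda^{-5N}).
\end{equation}
They have the following properties.
\begin{enumerate}
\item $\Psi=Gf+W+i\Phi+Y$, where $f=f^0+O(\lambda^{-1/2})$ is supported on wave indices with $f_{e_j}=z_j$, $\Phi=O(M^C)$ is real and supported on null indices, and $Y=O(\lambda^{-1}M^C)$.
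\item $E_j=\sigma_jz_j-Q(f^0)_{e_j}+O(\lambda^{-1/2})$.
\item Up to $O(\lambda^{-1/2})$ and a term independent of $y$, $V$ is $O(1)$ and each of its monomials contains a weak amplitude.
\item $(\re\Psi)_m=0$ whenever $\lambda k(m)+c(m)=0$.
\end{enumerate}
\end{prop}
\begin{proof}
We take $Y$ to be the sum of a function supported on far indices and a real function supported on null, non slow indices. Let $\cN_0$ be $\cN_2$ with $\n$ replaced by the multiplier $ik(m)$. Then
\[
\cN(\lambda^{-1}\Psi)=\cN_0(Gf+W+Y)+O(\lambda^{-1}M^C),
\]
because $\cN_0$ sees $\im\Psi$ only through its gradient. Moreover $\im\cN$ is a divergence, so it is $O(\lambda^{-1}M^C)$ on null indices. We now treat each class of indices.

On far indices, $|\lambda(w-|k|^2)|\geq\lambda$. Dividing by this factor turns $\mathcal R_m=0$ into a fixed point equation for $Y_m$.

On null indices, set $\partial_*=2\sum n_j\partial_{y_j}$. The imaginary and real parts of $\mathcal R=V$ are
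\begin{align}
(\hbar\partial_s-\partial_*)(W+Y)-\lambda^{-1}|c|^2\Phi&=\im\cN,\label{null1}\\
-(\hbar\partial_s-\partial_*)\Phi-\lambda^{-1}|c|^2(W+Y)&=\re\cN+V.\label{null2}
\end{align}
If $m$ is not slow, then $|n(m)|\geq1$. We invert $\partial_*$, and solve \eqref{null1} for $Y_m$ and \eqref{null2} for $\Phi_m$. If $m$ is slow and $c(m)\neq0$, then $|c(m)|\geq1$ and we solve \eqref{null1} for $\Phi_m$. If $m$ is slow and $c(m)=0$, both sides of \eqref{null1} vanish and we set $\Phi_m=0$. On slow indices \eqref{null2} defines $V$.

On wave indices, lemma \ref{coef} and \eqref{gauge} give
\[
G^{-1}\mathcal R=(D+\sigma\cdot\ell)f-Q(f)+(\text{terms of $\cN_0$ containing $Y$})+O(\lambda^{-1}M^C).
\]
On non principal indices we set this to zero and divide by $D$. The principal coefficients define the $E_j$.

We have obtained a fixed point problem for $Y$, $\Phi$ and the non principal part of $f$. Its components have the following sizes and Lipschitz constants:
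\[
\begin{array}{c|c|ccc}
&\text{size}&\text{in }f&\text{in }\Phi&\text{in }Y\\\hline
f&M^{-1}&M^{-1}&\lambda^{-1}M^C&M^C\\
\Phi&M^C&M^C&\lambda^{-1}M^C&M^C\\
Y&\lambda^{-1}M^C&\lambda^{-1}M^C&\lambda^{-1}M^C&\lambda^{-1}M^C
\end{array}
\]
In the variables $(f,\lambda^{-1/4}\Phi,\lambda^{1/2}Y)$ each iteration gains $O(1/M)$, so finitely many iterations give \eqref{red}. Comparison with \eqref{model} gives (1) and (2).

By \eqref{null2}, $-V$ is the slow part of $\cN_0(Gf)$ up to $O(\lambda^{-1/2})$. The null part of $\cN_0(Gf)$ is a constant multiple of $\sum_k|k|^2|f_k|^2$, since $|G_k|=1$. Now (3) follows from \eqref{weak}.

Finally, if $\lambda k+c=0$ then $k=c=0$, and the imaginary part of \eqref{red} gives
\[
\big(\hbar\partial_s-i(\lambda w+2n+\sigma\cdot\ell)\big)(\re\Psi)_m=O(\lambda^{-5N}).
\]
If $m$ is slow, $(\re\Psi)_m=W_m=0$. Otherwise $|\lambda w+2n|\geq1$, so this coefficient is negligible and can be deleted without affecting \eqref{red}.
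\end{proof}

\subsection{Structure of the reduced equations}
\begin{lemma}\label{structure}
There are real constants $h_\tau$, $B_\gamma$ and $\vartheta_\gamma^*>0$, all of modulus $\sim1$, with the following properties.
\begin{enumerate}
\item Up to $O(M^{-1})$, the part of $E$ that is linear in $(\theta,\overline\theta)$ and their derivatives is a sum over the triads $\tau:j_0=j_1+j_2$. Each contributes
\[
-M^{-1/2}h_\tau\big(\theta_\tau z_{j_1}z_{j_2},\ \overline{\theta_\tau}z_{j_0}\overline{z_{j_2}},\ \overline{\theta_\tau}z_{j_0}\overline{z_{j_1}}\big)\quad\text{to}\quad(E_{j_0},E_{j_1},E_{j_2}).
\]
\item Set $\kappa_\gamma=B_\gamma(\vartheta_\gamma^{*2}-\vartheta_\gamma^2)$. For $\theta=0$ we have $Q(f^0)_{e_j}=z_j\Omega_j$, where
\[
\Omega_j=M^{-2}\sum_{\gamma=\{i,j\}\in\cP}\kappa_\gamma|z_i|^2+O(M^{-3}).
\]
Each monomial of $\Omega_j$ contains a factor $|z_i|^2$ with $i$ weak or a neighbour of $j$.
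\end{enumerate}
\end{lemma}
\begin{proof}
Let $k_0=k_1+k_2$ with $k_1\perp k_2$, let $\eta$ be some $\eta_\tau$ or $\eta_\gamma$, and set $p_n=k_n\cdot\eta$. Then
\begin{equation}\label{nondeg}
\frac{|k_1|^2}{p_1}+\frac{|k_2|^2}{p_2}-\frac{|k_0|^2}{p_0}=\frac{|k_1|^2p_2^2+|k_2|^2p_1^2}{p_0p_1p_2},
\end{equation}
which has modulus $\sim M^{-2}$ by proposition \ref{offsets}(3). Consider $H=\overline{G_{k_0}}G_{k_1}G_{k_2}$. By \eqref{nondeg}, the terms $\theta_\tau e^{i\beta_\tau\cdot y}$ and $\vartheta_\gamma e^{\pm iy_\gamma}$ in $H$ have real coefficients of modulus $\sim M^{-1/2}$. Since $f^0=\sum z_je^{iy_j}+O(1/M)$, this proves (1).

Now let $\theta=0$. A monomial of weight $e_j$ in $Q(f^0)$ is $z_j$ times a monomial in $\vartheta,\sigma$ and the $|z_i|^2$. Terms of degree at least five in $z$ involve three divisions by $D$, so they are $O(M^{-3})$.

A cubic term arises when a pair $\gamma=\{i,j\}$ creates the index $\ell_\gamma+q$, which then interacts again with $i$. Let $k_0$ be the longest vector of the triad formed by $i$, $j$ and $k(\ell_\gamma)$. Let $H^\gamma$, equal to $H$ or $\overline H$, be the product of gauges in the first interaction. The second interaction has the conjugate factor. The coefficient of $|z_i|^2$ in $\Omega_j$, and that of $|z_j|^2$ in $\Omega_i$, is therefore
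\[
\Gamma^2|k_0|^4\sum_q\frac{|H^\gamma_q|^2}{D(\ell_\gamma+q)+\sigma\cdot\ell_\gamma}.
\]
We have $H^\gamma_0=1+O(1/M)$ and $H^\gamma_q=O(M^{-|q|/2})$. By proposition \ref{offsets}(2) and (4), the sum is
\[
\frac1{D(\ell_\gamma)}+\frac{C_\gamma\vartheta_\gamma^2}{M\,D(\ell_\gamma+e_\gamma)}+O(M^{-3}),\qquad 0<C_\gamma\sim1.
\]
The two denominators have modulus $\sim M^2$ and opposite signs. This gives the formula for $\Omega_j$.

Lastly, suppose a monomial of $\Omega_j$ contains no weak $|z_i|^2$. By (S1), the innermost product of its tree pairs $j$ with a strong neighbour $i$, so the monomial contains $|z_i|^2$.
\end{proof}

The imaginary parts of the reduced equations are governed by the momenta
\[
P_j=\sum_m\ell_j|\Psi_m|^2 .
\]
\begin{lemma}\label{noether}
Let $\nu\in\R^S$ be fixed, and assume that $\theta_\tau\equiv0$ whenever $\nu\cdot\beta_\tau\neq0$. Then
\begin{gather}
\hbar\,\partial_s(\nu\cdot P)=2\sum_j\nu_j\im(\overline{z_j}E_j)+O(\lambda^{-4N}),\label{cons}\\
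\nu\cdot P=\sum_j\nu_j|z_j|^2+\sum_{m\text{ non principal}}(\nu\cdot\ell)|f^0_m|^2+O(\lambda^{-1/2}).\label{expP}
\end{gather}
Every monomial in \eqref{expP} is a product of two monomials whose weights are not orthogonal to $\nu$.
\end{lemma}
\begin{proof}
Let $\partial_\nu=\sum\nu_j\partial_{y_j}$. By assumption $\partial_\nu W=0$, hence $\partial_\nu G_k=0$. Take the real scalar product of \eqref{red} with $\partial_\nu\Psi$, for the normalized measure in $y$.

The real multipliers in \eqref{lift} do not contribute. Neither does $\cN$, which is the gradient of \eqref{ham}, now integrated in $y$. Since $V$ is real and slow, it contributes $\int V\partial_\nu W=0$. As $|G_k|=1$, the remaining terms give \eqref{cons}.

In $\nu\cdot P$, the wave indices contribute $\sum(\nu\cdot\ell)|f_m|^2$. The far indices contribute terms quadratic in $Y$, and the null indices a multiple of $\int\Phi\,\partial_\nu Y$. This gives \eqref{expP}. The last statement follows from the definition of $P$.
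\end{proof}

\section{One step of the cascade}\label{secstep}
From now on $z_j=\sqrt{I_j}\geq0$. We call $I_j$ the action of $j$, and say that $j$ is \emph{present} if $I_j>0$. We take $\theta_\tau=0$ unless the three modes of $\tau$ are present. By the weight rule, $E_j=0$ for every absent mode.

We choose $\sigma=M^{-2}A^2\tilde\sigma$, where
\[
\tilde\sigma=\zeta_+\sigma^++\zeta_-\sigma^-,\qquad\sigma_j^\pm=\frac{|j|^2}{200}\pm\frac{(1,3)\cdot j}{20}.
\]
For $S'$ this formula is transported by the similarity. Note that $\tilde\sigma_{\pm a}=\zeta_\pm$ and $\tilde\sigma_{\pm b}=2\zeta_\pm$.

\subsection{Two waves}
\begin{lemma}\label{two}
Assume that only $\pm a$ are present. Let $\vartheta(s)=O(1)$, and let $\lambda^{-2N}\leq\bar P(s)\lesssim1$ have all its derivatives $O(\bar P)$. One can choose $I_{\pm a}\sim\bar P$ and $\zeta_\pm=O(1/M)$, depending locally on $\vartheta$ and $\bar P$, so that
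\[
P_{\pm a}=\bar P+O(\lambda^{-5N}),\qquad E_{\pm a}=\frac{i\hbar\,\partial_s\bar P}{2z_{\pm a}}+O(\lambda^{-3N}).
\]
The same holds for $\pm b$.
\end{lemma}
\begin{proof}
By \eqref{weak} and the weight rule, $E_j/z_j=\sigma_j+O(\lambda^{-1/2})$ and $P_j=I_j(1+O(\lambda^{-1/2}))$ for $j=\pm a$. We solve $\re E_j/z_j=0$ and $P_j/\bar P=1$ for $(\sigma_j,I_j/\bar P)$ by iteration. Then \eqref{cons} gives $\im E_j$.
\end{proof}
The \emph{pure state} at $a$ is the one given by $\vartheta=0$ and $\bar P=\cE/|a|^2$. The pure state at $b$ is given by $\vartheta=0$ and $\bar P=\cE/|b|^2$. The aim of this section is the following.

\begin{prop}\label{step}
There are smooth data $(z,\theta,\vartheta,\sigma)=O(1)$ on an $s$-interval of length $O(\log\lambda)$, equal to the pure state at $a$ near its beginning and to the pure state at $b$ near its end, such that
\[
E_j=O(\lambda^{-N})\ \ (j\in S),\qquad z_j=O(A)\ \ (j\text{ weak}),\qquad\sum|j|^2I_j=2\cE+o(1).
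\]
\end{prop}

\subsection{The moves}
A \emph{rest state} is a set of constant data with $\theta=0$, $\kappa,\zeta=O(M^{-1/2})$ and $E=O(\lambda^{-3N})$. Using lemma \ref{two}, we first raise $\vartheta$ from $0$ to $\vartheta^*$. This joins each pure state to a rest state with the same momenta. From then on we use $\kappa$ as the unknown in place of $\vartheta$.

Rest states are joined by moves of two kinds. A move is specified by a set of \emph{active} triads, one \emph{pivot} mode for each of them, a reference path $\bar I(s)$, and a flux scale $J(s)$. The other $\theta_\tau$ vanish.

\paragraph{Growth moves}
Starting from $\pm a$, we perform five moves, with active triads $\pm\tau_1$, $\pm\tau_2$, $\pm\tau_3$, $\pm\tau_4$, $\pm\tau_5$ in this order. Starting from $\pm b$, we perform four moves, with active triads $\pm\tau_5$, $\pm\tau_4$, $\pm\tau_3$, $\pm\tau_1$.

In each move the two active triads are disjoint. Each of them has as \emph{new} modes either its longest vector or its two orthogonal vectors, and its other modes are already present. We choose one new mode in each triad as pivot, and set
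\[
\bar I(s)=I^{\rm old}\pm J(s)(\beta_\tau+\beta_{-\tau}).
\]
Here $I^{\rm old}$ belongs to the previous rest state, and the sign gives the new modes the action $J$.

In the $n$-th move, $J$ increases from $\lambda^{-2N}$ to $10^{-n}A^2$ on an interval of length $O(\log\lambda)$. It is constant on $[0,1]$ and near the end, and its derivatives are $O(J)$. The factors $10^{-n}$ ensure that all old modes keep an action $\gtrsim A^2$. The moves starting from $\pm b$ are run backward in time, which changes nothing in the estimates.

\paragraph{The transfer move}
The growth moves end at two rest states in which all modes are present. Call their actions $I^a$ and $I^b$. In $I^a$ all actions except those of $\pm a$ are $\sim A^2$, and similarly for $I^b$.

We activate all ten triads, and take $J=1$ and the pivots $\pm v_1,\pm v_3,\pm v_4,\pm v_6,\pm b$. We set $\bar I=(1-\varrho)I^a+\varrho I^b$. Here $\varrho(s)$ goes from $0$ to $1$ on an interval of length $O(\log\lambda)$, is constant near the ends, and has derivatives $O(\min(\varrho,1-\varrho)+A^2)$.

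\paragraph{The equations}
In every move the derivatives of $\bar I_j$ are $O(\bar I_j)$. The matrix $(\beta_{\tau,j})$, with $\tau$ active and $j$ a pivot, is triangular with diagonal entries $\pm1$. Hence, for each present mode $j$ that is not a pivot, there is a unique
\[
\nu^j\in e_j+\operatorname{span}\{e_i:\ i\text{ pivot}\}
\]
orthogonal to the active $\beta_\tau$. Define
\[
\mu_j=A^2+\sum_{\substack{i\text{ strong}\\\{i,j\}\in\cP}}\bar I_i,\qquad\mu_j'=\frac{A^2\bar I_j}{A^2+\bar I_j}.
\]
We keep $I_j=\bar I_j$ for the pivots. For the other present modes and the active triads we write
\begin{equation}\label{ansatz}
I_j=\bar I_j+\mu_j'\xi_j,\qquad\theta_\tau=\frac{i\hbar M^{1/2}J}{2h_\tau z_\tau}\,\xi_\tau,
\end{equation}
where $z_\tau$ is the product of the three $z_j$ in $\tau$. The unknown is the real vector $X=(\xi_j,\xi_\tau,\kappa_\gamma,\zeta_\pm)$.

A superscript $0$ on $E$ or $P$ denotes the value at $\theta\equiv0$. Let $\cF(X)$ be the vector with components
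\begin{align}
&M^2\mu_j^{-1}z_j^{-1}\re E_j,&&j\text{ present},\label{R}\\
&J^{-1}\big(\partial_sP_j^0+2\hbar^{-1}z_j\im(E_j-E_j^0)\big),&&j\text{ a pivot},\label{F}\\
&(\mu_j')^{-1}(\nu^j\cdot P-\pi_j),&&j\text{ present, not a pivot}.\label{C}
\end{align}
The constant $\pi_j$ is the value of $\nu^j\cdot P$ for the constant data given by $\bar I(0)$, $\theta=0$, and the $\kappa,\zeta$ of the previous rest state.

\subsection{Resolution}
\begin{lemma}\label{approx}
Suppose that $\xi_\tau=O(1)$ and that the other components of $X$ are $O(M^{-1/4})$. Then \eqref{R}, \eqref{F} and \eqref{C} are respectively equal to
\begin{equation}\label{lin}
\mu_j^{-1}\Big(A^2\tilde\sigma_j-\sum_{\gamma=\{i,j\}}\kappa_\gamma\bar I_i\Big),\qquad J^{-1}\partial_s\bar I_j-\sum_\tau\beta_{\tau,j}\xi_\tau,\qquad\xi_j,
\end{equation}
up to remainders $O(M^{-1/2})$. The remainders are smooth functions of $s$ and of finitely many derivatives of $X$, with Lipschitz constant $O(M^{-1/4})$ in the latter.
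\end{lemma}
\begin{proof}
Every amplitude of $j$ is $O(z_j)$. By \eqref{ansatz}, $\theta_\tau$ and its derivatives are bounded by a constant times
\begin{equation}\label{theta}
\hbar M^{1/2}A^{-3},\qquad\hbar M^{1/2}A^{-2}\sqrt J,\qquad\hbar M^{1/2}A^{-1},
\end{equation}
in the transfer move, in a growth move with one new mode per triad, and in a growth move with two, respectively. All these bounds are at most $\lambda^{-4/5}$.

We also use the weight rule for new modes. If $j$ is the only new mode of $\tau$, each monomial whose weight has nonzero $j$-th component contains an amplitude of $j$ or a factor $\theta_\tau$ (possibly conjugated or differentiated). If $j$ and $j'$ are both new, each monomial whose weight is not orthogonal to $e_j-e_{j'}$ contains an amplitude of $j$ or $j'$. So for a new mode every monomial of $E_j$ is $O(z_j)$, and those containing $\theta$ are $O(\lambda^{-4/5}z_j)$.

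\emph{Equation \eqref{R}.} All other present modes have $z_j\gtrsim A$. In every case, therefore,
\[
E_j/z_j=\sigma_j-\Omega_j+O(\lambda^{-1/2}/A),\qquad\lambda^{-1/2}/A\leq A^2M^{-3}.
\]
By lemma \ref{structure}(2), the remainder in $\Omega_j$ is $O(M^{-3}\mu_j)$. Replacing $I_i$ by $\bar I_i$ leaves the bilinear terms $\kappa_\gamma\xi_i\mu_i'/\mu_j$, which satisfy the stated bounds.

\emph{Equation \eqref{F}.} For a pivot, $I_j=\bar I_j\lesssim J$, and lemma \ref{noether} gives $P_j^0=\bar I_j(1+O(M^{-2}))$. The main term of lemma \ref{structure}(1) contributes $-\sum_\tau\beta_{\tau,j}\xi_\tau$.

Any other monomial of $\overline{z_j}E_j$ that is linear in $\theta_\tau$ has coefficient $O(1/M)$. It has weight zero, so it contains an amplitude of each mode of $\tau$. Its contribution to $\overline{z_j}E_j$ is thus $O(\hbar JM^{-1/2})$. The terms at least quadratic in $\theta$ are $O(\hbar^2MA^{-6}J)$, by \eqref{theta} and the weight rule. This is $O(\hbar J/M)$.

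\emph{Equation \eqref{C}.} By \eqref{expP} and \eqref{weak}, $\nu^j\cdot P=\nu^j\cdot I+O(A^2M^{-2})$. If $j$ is new, then $\nu^j=e_j-e_{j'}$ with $j'$ the other new mode of its triad. The last statement of lemma \ref{noether} then improves the error to $O(JM^{-2})$. In both cases the error is $O(\mu_j'M^{-2})$.

In a growth move $\nu^j\cdot\bar I$ is constant, which gives the claim. In the transfer move it is constant up to $O(A^2M^{-2})$, by \eqref{match} below, whose proof uses only the growth moves.

All these estimates were made monomial by monomial, and differentiating $z_j$ or $\theta_\tau$ with respect to $X$ preserves their bounds. This gives the Lipschitz estimates.
\end{proof}

\begin{lemma}\label{inverse}
The linear part of \eqref{lin} has a right inverse $\mathcal S(s)=O(1)$. It acts separately on the three groups of equations, and is constant where $\bar I$ is constant.
\end{lemma}
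\begin{proof}
Only the first group needs an argument. Given $\mathsf r=O(1)$, we must solve
\begin{equation}\label{kerr}
A^2\tilde\sigma_j-\sum_{\gamma=\{i,j\}}\kappa_\gamma\bar I_i=\mu_j\mathsf r_j\qquad(j\text{ present}).
\end{equation}
At each time $\bar I_{\pm a}\sim1$ or $\bar I_{\pm b}\sim1$. By a partition of unity in $\varrho$, it suffices to treat these two cases separately. Call the two dominant modes \emph{roots}. We assign \emph{parents} to the other modes by the following rules and their opposites, omitting absent modes:
\[
\begin{array}{ll}
\text{roots }\pm a:&v_1,\dots,v_5\leftarrow a;\quad b\leftarrow v_5;\quad v_6\leftarrow v_4,b.\\[1mm]
\text{roots }\pm b:&v_5,v_6\leftarrow b;\quad a\leftarrow v_5;\quad v_4\leftarrow v_6,a;\quad v_3\leftarrow v_4,a;\quad v_1,v_2\leftarrow a.
\end{array}
\]
A parent of $j$ is a neighbour of $j$ and comes earlier in the list. By (S2) and the order of the growth moves, the sum of the actions of the parents of $j$ is $\gtrsim\mu_j$. Every child $i$ of $j$ satisfies $\bar I_i\lesssim\mu_j$.

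Give $\kappa_\gamma$ a common value on all pairs joining $j$ to its parents, and the value zero on pairs not in the list. For given $\zeta$, we solve \eqref{kerr} for the modes that are not roots, starting from the end of the list. This gives $\kappa=O(|\mathsf r|+|\zeta|)$.

It remains to choose $\zeta$ so as to satisfy the two root equations, for which $\mu_j=A^2$. When $\zeta=0$, their left hand sides are $O(A^2|\mathsf r|)$. To find their dependence on $\zeta$, take $\mathsf r=0$ and set $Z_{\{i,j\}}=\kappa_{\{i,j\}}\bar I_i\bar I_j$. For a mode $j$ that is not a root, \eqref{kerr} says that
\[
A^2\bar I_j\tilde\sigma_j-\sum_{i\text{ child of }j}Z_{\{i,j\}}
\]
is shared among the pairs joining $j$ to its parents, with nonnegative proportions. The source terms of the weak modes are $O(A^4|\zeta|)$. The source term of the other strong mode reaches its root through $\pm v_5$, with one change of sign. Hence the left hand side of each root equation, multiplied by the action of the root, is
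\[
A^2\big((\bar I_{\pm a}+2\bar I_{\pm b})\zeta_\pm+O(A^2|\zeta|)\big).
\]
Since $\bar I_{\pm a}+2\bar I_{\pm b}\sim1$, we can solve with $\zeta=O(|\mathsf r|)$. Derivatives in $s$ obey the same bounds, because those of $\bar I_j$ are $O(\bar I_j)$.
\end{proof}

\begin{proof}[Proof of proposition \ref{step}]
Consider a growth move. Define $X^0$ by taking $\xi_j=0$, the $\kappa,\zeta$ of the previous rest state, and the $\xi_\tau$ that cancel the second expression in \eqref{lin}. Then $\cF(X^0)=O(M^{-1/2})$.

Near $s=0$, $\cF(X^0)$ is a constant vector $\cF_0$, whose components \eqref{F} and \eqref{C} vanish. Its components \eqref{R} correspond to values $\re E_j=O(\lambda^{-N})$, since the previous rest state has only been modified by amplitudes $O(\lambda^{-N})$. Let $\omega(s)$ be a cutoff equal to $1$ near $0$ and vanishing for $s\geq1$. Iterate
\[
X^{n+1}=X^n-\mathcal S\big(\cF(X^n)-\omega\cF_0\big).
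\]
By lemmas \ref{approx} and \ref{inverse}, each iteration multiplies the defect by $O(M^{-1/4})$. After a bounded number of them we obtain
\[
X=X^0+O(M^{-1/2}),\qquad\cF(X)=\omega\cF_0+O(\lambda^{-5N}).
\]
Only finitely many derivatives are lost, so no convergence issue arises.

Since $\bar I$ is constant on the support of $\omega$, \eqref{R} gives $\re E_j=O(\lambda^{-N})$ there. Elsewhere $\re E_j=O(\lambda^{-5N})$. For a pivot $j$, apply \eqref{cons} with $\theta\equiv0$ and $\nu=e_j$. Combined with \eqref{F}, it gives $z_j\im E_j=O(\lambda^{-4N})$. For the other present modes, the same bound follows from \eqref{C} and \eqref{cons} with $\nu=\nu^j$. As $z_j\gtrsim\lambda^{-N}$, we get $\im E_j=O(\lambda^{-3N})$.

The iteration is local in $s$. Near $s=0$ it leaves $X^0$ unchanged. Near the end it produces constants, and $\xi_\tau$ remains zero because \eqref{F} vanishes for constant data with $\theta=0$. So the move ends at a rest state, and all the growth moves can be performed in turn.

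Now let $\nu$ be orthogonal to all ten $\beta_\tau$. Each growth move preserves $\nu\cdot P$ up to $O(\lambda^{-2N})$, the size of the seeded actions. Since $|b|^2=2|a|^2$, \eqref{net} shows that $\nu\cdot P$ has the same value at the two pure states, up to $O(\lambda^{-5N})$. The two rest states to be joined by the transfer therefore satisfy
\begin{equation}\label{match}
\nu\cdot P^a=\nu\cdot P^b+O(\lambda^{-2N}).
\end{equation}
For the transfer we run the same iteration with $\omega=0$, interpolating $\kappa$ and $\zeta$ with $\varrho$ in $X^0$. By \eqref{match}, $\cF(X^0)=O(\lambda^{1-2N})$ near both ends, so $X-X^0=O(\lambda^{1-2N})$ there. The equations $E_j=O(\lambda^{-N})$ follow as before.

We have obtained finitely many paths. Each is constant near its ends, and consecutive paths match up to $O(\lambda^{-N})$. We join them by cutoffs on intervals of length one. This preserves $E=O(\lambda^{-N})$, since $E$ is a polynomial with bounded coefficients. The other assertions follow from the form of $\bar I$ and from $w(\beta_\tau)=0$.
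\end{proof}

\section{Blow up}\label{secend}
\paragraph{Estimates for one step}
Fix $p\geq1$, and set $N=3p+5$, $\delta_p=\delta_0/p$ and $\delta=\delta_{p+1}$. Assume that $\lambda^{\delta_{p+1}}\leq M\leq\lambda^{\delta_p}$. Insert the data of proposition \ref{step} in proposition \ref{reduction}, and evaluate at the phases \eqref{phases}. We obtain
\begin{equation}\label{appr}
i\partial_t\psi+\Delta\psi-\cN(\psi)=V+R,\qquad R=O(\lambda^{-N}),
\end{equation}
and $r=\re\psi$ has zero mean.

A derivative in $(t,x)$ costs $O(\lambda^2)$ in general, but only $O(M^2)$ on $V$, which is slow. Let $V^\flat$ be $V$ minus its spatial mean. Proposition \ref{reduction}(3) gives $\|V^\flat\|_{C^p}\lesssim AM^{2p}\leq\lambda^{-3/100}$. So, for $\lambda$ large in terms of $p$, the step lasts a time at most $M^{-1/2}$, and
\begin{equation}\label{bounds}
\|R\|_{C^p}\leq\lambda^{-p},\quad\|V^\flat\|_{C^p}\leq\lambda^{-1/50},\quad\|\psi\|_\infty\leq\lambda^{-1/2},\quad\|\psi\|_{C^q}\leq\lambda^{2q}\ \ (q\leq p).
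\end{equation}
Moreover $\n\psi=\sum_{j\text{ strong}}i\,j\,z_je^{iy_j}+o(1)$ uniformly. Hence
\begin{equation}\label{energy}
\|\n\psi\|_\infty\leq3\sqrt\cE,\qquad\Big|\frac1{(2\pi)^2}\int_{\T^2}|\n\psi|^2dx-2\cE\Big|\leq\frac1p.
\end{equation}

\paragraph{The sequence of steps}
Let $\lambda_n=2^{\lfloor n/2\rfloor}$. Step $n$ uses the configuration $S$ if $n$ is even, and $S'$ if $n$ is odd. The vector $\lambda b$ of one step is then the vector $\lambda a$ of the next.

Choose a large $p_1$ and a rapidly increasing sequence $(n_p)_{p\geq p_1}$. For $n_p\leq n<n_{p+1}$, we use the parameter $p$ and
\[
M_n=\max\big(\lambda_{n_p}^{\delta_p},\lambda_n^{\delta_{p+1}}\big).
\]
If $n_p$ increases fast enough, the above estimates apply, $M_n\leq M_{n+1}\leq2M_n$, and $M_n\geq n^4$. In particular the durations are summable.

For the first step we take $c_a=c_{-a}=\lceil M\rceil(1,21)$, which is admissible. Afterwards we take as $c_{\pm a}$ the offsets $c_{\pm b}$ of the previous step. They are admissible by proposition \ref{offsets}(5).

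\paragraph{Gluing}
Compare the final pure state of one step with the initial pure state of the next, using the smaller of the two values of $N$. They have the same two wave vectors and the same prescribed value of $\lambda^{-2}P$. Both have $W=0$, and their only null index is $m=0$.

Written in the normalization of the second step, both profiles solve the fixed point problems of proposition \ref{reduction} and lemma \ref{two} up to $O(\lambda^{1-N})$. These problems are contractions. So the profiles and the corrections $\sigma$ differ by $O(\lambda^{1-N})$.

We match the phases and interpolate by a cutoff on an $s$-interval of length one. The resulting error in \eqref{appr} is $O(\lambda^{3-N})$, so \eqref{bounds} and \eqref{energy} persist.

To start from rest, apply lemma \ref{two} with the parameters of the first step and $\vartheta=0$. Let $\bar P$ increase from $\lambda^{-2N}$ to $\cE/|a|^2$, with derivatives $O(\lambda^{-N}\bar P)$. This takes a long but finite time, and gives $E=O(\lambda^{-N})$. The initial profile is $O(\lambda^{-N})$, and we join it to zero by a cutoff. Both \eqref{bounds} and the first bound in \eqref{energy} hold during this phase.

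\paragraph{End of proof of theorem \ref{main}}
We now have a smooth $\psi$ on a finite interval $[0,T)$, vanishing near $t=0$ and satisfying \eqref{appr}. It remains to remove the error in the mass equation $\partial_t\rho+\dv(\rho\n\phi)=\im R$.

Since $r$ has zero mean, so does $\im R$. Let $\phi'$ be the zero mean solution of
\[
\dv(\rho\n\phi')=-\im R.
\]
For each fixed $q$, elliptic regularity for this equation and its time derivatives, together with \eqref{bounds}, gives $\|\phi'\|_{C^q}\leq C_q\lambda_n^{C_q-p}$ on step $n$, as soon as $p\geq C_q$. Here $C_q$ depends only on $q$.

The pair $\rho=1+r$, $u=\n(\phi+\phi')$ solves \eqref{EK} exactly, with the potential
\[
V+\re R-\partial_t\phi'-\n\phi\cdot\n\phi'-\tfrac12|\n\phi'|^2,
\]
from which we subtract its spatial mean. Since $p\to\infty$ as $t\to T$, \eqref{bounds} shows that every derivative of this potential tends uniformly to zero. Its extension by zero is therefore $C^\infty$. It has $C^{p_0}$ norm at most $\varepsilon$ if $p_1$ and $n_{p_1}$ are large.

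Assertions (1) and (2) follow from \eqref{bounds} and \eqref{energy}. Finally, the corrected $\psi$ tends to zero in $L^2$, while $\|\n\psi\|_{L^2}$ has a positive limit. Assertion (3) then follows from
\[
\|\n\psi\|_{L^2}\leq\|\psi\|_{L^2}^{s/(1+s)}\|\n\psi\|_{H^s}^{1/(1+s)}.
\]
This completes the proof. \qed

\begin{proof}[Proof of corollary \ref{dicho}]
If $\rho K$ is not constant, apply theorem \ref{main} at a point where $(\rho K)'\neq0$. If $K=c/\rho$, then for a suitable normalization of $\phi$ the function $U=\sqrt\rho\,e^{i\phi/(2\sqrt c)}$ solves
\[
i\partial_tU+\sqrt c\,\Delta U=\frac{g(|U|^2)+V}{2\sqrt c}\,U.
\]
While $|U|$ stays in a compact subset of $(0,\infty)$, the composition estimate gives $\frac d{dt}\|U\|_{H^s}\leq C_s(1+\|U\|_{H^s})$. Gronwall's lemma concludes.
\end{proof}

\begin{proof}[Proof of corollary \ref{corNLS}]
With $U=\sqrt\rho\,e^{i\phi/2}$, equation \eqref{QNLS} becomes \eqref{EK} with $K=1/\rho+2h'^2$, $g=2\rho$ and the potential $2V$. Theorem \ref{main} applies.
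\end{proof}

\appendix
\section{Choice of the offsets}\label{app}
We prove proposition \ref{offsets}.

\paragraph{The space of offsets}
Let $\cC$ be the affine space of real families $(c_j)_{j\in S}$ with the given $c_{\pm a}$ and with $n(\beta_\tau)=0$ for all $\tau$. Its direction is a fixed rational subspace. It contains the integer point given by $c_j=c_a$ for $j\neq-a$.

Set $h=(c_a+c_{-a})/2$. For any $h'\in h+\R a^\perp$, the family with $c_j=h'$ for all $j\neq\pm a$ belongs to $\cC$. The following variations also preserve $\cC$:
\begin{enumerate}
\item[(i)] adding a multiple of $j^\perp$ to $c_j$, for one $j\neq\pm a$;
\item[(ii)] adding $t$ to $n_{\pm v_1}$ and $-t$ to $n_{\pm v_2}$;
\item[(iii)] adding $t$ to $n_{v_6},n_b$ and $-t$ to $n_{-v_5},n_{-b}$.
\end{enumerate}
In (ii) and (iii), $c_j$ is moved parallel to $j$. By \eqref{net}, $b\cdot c_b=b\cdot c_{-b}$ on $\cC$. By (i) and (iii), $\cC$ contains a point $c^*=O(M^2)$ with $c^*_{\pm b}=0$.

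\paragraph{The divisors with $q=0$}
We claim that if $\ell$ is a non principal wave index and $D(\ell)$ is constant on $\cC$, then $|D(\ell)|\geq M$. Write $k=k(\ell)$.

Suppose first that $\ell$ is supported in $\{\pm a\}$. Then $k=ta$ and $\ell_a+\ell_{-a}=t^2$, with $t$ an integer and $|t|\geq2$. We find $D=2t(1-t^2)\,a\cdot h$, and \eqref{adm} applies.

Otherwise, (i) shows that every $j\neq\pm a$ in the support of $\ell$ is parallel to $k$. By (S3), $k$ is not parallel to $a$, so $\ell_a=\ell_{-a}$. Also $k$ is a nonzero integer multiple of a mode. Evaluating at $c_j=h'$ gives
\[
D=2\,k\cdot h'\Big(1-\sum_{j\neq\pm a}\ell_j\Big)-4\ell_a\,k\cdot h.
\]
This does not depend on $h'$. Hence $\sum_{j\neq\pm a}\ell_j=1$ and $D=-4\ell_ak\cdot h$. If $\ell_a\neq0$, we conclude by \eqref{adm}.

It remains to show that $\ell_a=0$ forces $\ell$ to be principal. If $\ell$ is supported on one pair $\pm j$, then $(\ell_j-\ell_{-j})^2=\ell_j+\ell_{-j}=1$, so $\ell$ is principal.

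Otherwise $\ell$ is supported on $\{\pm v_1,\pm v_4\}$. Write $k=tv_1$ and $\Sigma=\ell_{v_1}+\ell_{-v_1}$. The condition $w=|k|^2$ and the variation (ii) give
\[
3\Sigma=4-t^2,\qquad\Sigma=t(\ell_{v_1}-\ell_{-v_1}).
\]
So $t$ divides $4$. If $|t|=4$, then $\Sigma=-4$ while $\ell_{v_1}-\ell_{-v_1}$ is odd, which is impossible. If $|t|=2$, then $\ell_{\pm v_1}=0$. If $|t|=1$, then $\Sigma=1$ and $\ell_{v_1}-\ell_{-v_1}=t$, whence $\ell_{\pm v_4}=0$. In the last two cases we are back to a single pair. This proves the claim.

\paragraph{Choice of the $c_j$}
Write $k_\gamma=k(\ell_\gamma)$ and $D_\gamma=D(\ell_\gamma)$. The following affine functions are not constant on $\cC$.
\begin{itemize}
\item $k\cdot\eta_\tau$, for $k\neq0$. Each triad contains two non parallel modes other than $\pm a$, and we apply (i).
\item $k\cdot(c_b+c_{-b})$, for $k\neq0$, by (i) and (iii).
\item $D_\gamma$. Indeed $k_\gamma$ is parallel to neither mode of $\gamma$, so $D_\gamma$ changes under (i) exactly when $j\in\gamma\setminus\{\pm a\}$.
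\item $D_{\gamma'}\pm tD_\gamma$, when $\gamma'\neq\gamma$ and $k_{\gamma'}=tk_\gamma$. It suffices to find a mode other than $\pm a$ in exactly one of the two pairs. If there is none, the pairs are $\{a,j\}$ and $\{-a,j\}$. Then $j\perp a$, and the vectors $j\pm a$ are not parallel, a contradiction.
\end{itemize}
Restrict this list to integer $k$ with $|k|\leq20L$, and add to it the non constant $D(\ell)$ with $|\ell|\leq L$. The linear parts of these functions belong to a finite set depending only on $L$.

Consider the integer points of $\cC$ within distance $M^2$ of $c^*$. Each function in the list has modulus at most $\epsilon M^2$ on a proportion $O(\epsilon)+o(1)$ of them. For $\epsilon$ small, we can choose a point where all have modulus at least $\epsilon M^2$. This gives (1), (5), the case $q=0$ of (2) and (4), and the statement on $\eta_\tau$ in (3).

\paragraph{Choice of the $\eta_\gamma$}
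We choose them one after the other, as integer points of the rectangles
\[
C_1M\leq\operatorname{sgn}(D_\gamma)\,(2k_\gamma\cdot\eta-D_\gamma)\leq2C_1M,\qquad|k_\gamma^\perp\cdot\eta|\leq M^2,
\]
where $C_1$ is a large constant. Any such point satisfies the requirements of (4) on $D(\ell_\gamma\pm e_\gamma)$. By the previous paragraph it also satisfies (3) when $k$ is parallel to $k_\gamma$, and the requirement on $D(\ell_{\gamma'}\pm e_\gamma)$ when $k_{\gamma'}$ is parallel to $k_\gamma$.

The other requirements in (3) and (4) exclude boundedly many strips of width $\epsilon'M^2$, transverse to the long side of the rectangle. Requirement (2), for the indices whose last nonzero entry of $q$ is $q_\gamma$, excludes boundedly many strips of width at most $M$. Together these strips contain a proportion $O(\epsilon'+1/C_1)+o(1)$ of the integer points. A suitable point therefore exists for $C_1$ large and $\epsilon'$ small. \qed

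\end{document}
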